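\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\A}{\mathcal A}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\step}[1]{\smallskip\noindent{\sc Step #1.}\ }

\begin{document}
\title[Detached Shocks Ahead of Prescribed Bodies]
{Detached Transonic Shocks Ahead of Prescribed Convex Bodies in
Two-Dimensional Compressible Euler Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the two-dimensional steady complete Euler system, at every upstream Mach
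number $M_0>1$ and for every adiabatic exponent $\gamma>1$, we construct a
global flow with a detached shock ahead of a prescribed bounded blunt body. The
body is convex and symmetric, and its curvature does not decrease from the nose
to the shoulder. The circular cylinder is an example. Behind the shock the flow
is subsonic and rotational. It leaves the body along free streamlines enclosing
gas at rest, whose pressure may be any number between the sonic and the
normal-shock pressures. The shock can thus be of weak or of strong type at
infinity. For pointed bodies we find the back pressure at which detachment
becomes possible.

This is a free boundary problem for an elliptic-hyperbolic system, in which the
shock, the entropy, the wake and the separation point are all unknown, and
nothing is small. We obtain the pressure and the flow angle as a quasiconformal
map onto a region bounded by the shock polar and by an unknown monotone curve. A
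variational inequality selects this curve. A new monotonicity property of
isobaric streamlines in rotational flow then shows that the resulting body is
the prescribed one.
\end{abstract}
\maketitle

\section{Introduction}

Writing about supersonic flow past a wedge, Courant and Friedrichs stressed
\cite[pp.~317--318]{CF} that
\begin{quote}
``the problem of determining which of the possible shocks occurs cannot be
formulated and answered without taking the boundary conditions at infinity into
account,''
\end{quote}
and they proposed the downstream pressure as the quantity to prescribe. If the
obstacle is blunt, no attached shock is available, and one expects a curved shock
standing ahead of it. We prescribe the obstacle, the uniform upstream flow and
the pressure $p_b$ in the wake, and prove the following for the complete Euler
system.
\begin{itemize}
\item[(i)] A global detached shock, with subsonic flow behind it, exists at
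every supersonic Mach number ahead of each symmetric convex blunt body whose
curvature does not decrease from the nose to the shoulder.
\item[(ii)] Every $p_b$ between the sonic and the normal-shock pressures is
allowed. At infinity the shock tends to the oblique shock with downstream
pressure $p_b$, whether that shock is weak or strong.
\item[(iii)] If such a body is pointed, with nose angle below the detachment
angle, then a detached shock exists when $p_b$ lies above the pressure of the
strong attached shock, and none exists when $p_b$ lies below it.
\end{itemize}

Attached transonic shocks have been studied in depth. For their stability in the
Euler system see Fang \cite{Fa}, Yin and Zhou \cite{YZ}, and Chen, Chen and
Feldman \cite{CCF}. Fang, Liu and Yuan \cite{FLY} proved that several piecewise
constant transonic patterns are unique without any smallness assumption. They
combined the elliptic system for the pressure and the flow angle with the
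geometry of the shock polar, and that combination is our starting point.

Much less has been proved about detached shocks, although their hodograph
description is classical \cite{BS,Gu}. The existence theorems known to us concern
potential flow. Chen, Christoforou and Jegdi\'c \cite{CCJ} treated a sharp wedge
in a bounded domain. Bae and Xiang \cite{BX} treated an infinite wedge with a
rounded tip at large Mach number, with the strong shock at infinity. In
\cite{BX2} they posed the case of the Euler system as an open problem. Recently
Elling \cite{E} obtained bow shocks of weak type at infinity, at every Mach
number, for infinitely many convex wedges. His wedges are produced by a hodograph
construction and are not prescribed. As he explains, subsonic flow cannot be
expected along an arbitrary convex wall, because the Mach number obeys no maximum
principle there.

We overcome this by letting the flow separate when its pressure has fallen to
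$p_b$. This is the Brillouin--Villat principle of the theory of wakes. Leray
\cite{L} carried it out for incompressible potential flow, and our curvature
condition comes from his work. Br\'ezis and Duvaut \cite{BD} studied such wakes
by a variational inequality in the hodograph plane. For subsonic cavities without
shocks see \cite{ACF}. The use of quasiconformal maps and polygonal
approximations in subsonic flow is also classical \cite{Be,M}.

In our problem the hodograph equation is nonlinear and nonlocal, since the
entropy on each streamline is set by the unknown shock. We approximate the image
of the body by a staircase, and determine the stairs and the entropy together by
one fixed point argument. This gives only inequalities between the computed wall
and the prescribed body. They become equalities by Lemma \ref{key}, which says
that an isobaric part of the wall flattens in the downstream direction, whatever
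the vorticity.

The problem and the theorems are stated in \S2. In \S3 we reduce the Euler system
to a mapping problem, and in \S4 we construct approximate flows. The theorems are
proved in \S5 and \S6.

\section{Shock Polar, Physical Problem and Main Results}

\subsection{The Euler System and the $p$--$\theta$ Shock Polar}
Steady flow of a polytropic gas with $\gamma>1$ is governed by
\begin{equation}\label{euler}
\operatorname{div}(\rho\mathbf u)=0,\qquad
\operatorname{div}(\rho\mathbf u\otimes\mathbf u)+\nabla p=0,\qquad
\frac{q^2}2+\frac{\gamma p}{(\gamma-1)\rho}=b_0 .
\end{equation}
Here $\mathbf u=(u,v)$ and $u+iv=qe^{i\theta}$. The constant $b_0$ is fixed by
the upstream state $U_0$, which has pressure $p_0$, density $\rho_0$, velocity
$(u_0,0)$ and Mach number $M_0>1$. We put $m_0=\rho_0u_0$.

The total pressure $P$ is defined by
$q^2=2b_0\bigl(1-(p/P)^{(\gamma-1)/\gamma}\bigr)$. It is a decreasing function
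of the entropy. The quantities $\rho$, $q$ and the Mach number $M$ are functions
of $(p,P)$, and $M$ is an increasing function of $P/p$. We set
\[
\tau=\frac1{\rho q},\qquad a=\frac{1-M^2}{\rho^2q^3},
\qquad\text{so that}\quad \p_pq=-\tau,\quad \p_p\tau=a .
\]
Let $\p_s$ and $\p_n$ be the derivatives in the directions $e^{i\theta}$ and
$ie^{i\theta}$. For $C^1$ flows with $q>0$, system \eqref{euler} is equivalent to
\begin{equation}\label{nat}
\p_sP=0,\qquad \tau\,\p_np=-q\,\p_s\theta,\qquad \tau\,\p_n\theta=a\,\p_sp .
\end{equation}

The shocks with upstream state $U_0$ that satisfy the entropy condition are
parametrized by their downstream pressure $t\in(p_0,p^+]$, where $p^+$ belongs to
the normal shock. Up to reflection, such a shock has inclination
$\beta(t)\in(0,\pi/2]$, downstream flow angle $\Theta(t)\ge0$ and downstream
total pressure $\PP(t)$. We use these standard facts \cite{CF}.
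\begin{itemize}
\item $\beta$ is strictly increasing and $\PP$ is strictly decreasing. We have
$\beta(p^+)=\pi/2$ and $P^+:=\PP(p^+)>p^+$.
\item $\Theta$ increases strictly to its maximum $\theta_*<\pi/2$ at $t=p_*$, and
then decreases strictly to $\Theta(p^+)=0$. Shocks with $t<p_*$ are \emph{weak}
and shocks with $t>p_*$ are \emph{strong}.
\item The downstream flow is subsonic exactly when $t>p_{sonic}$, where
$p_{sonic}<p_*$.
\item The \emph{polar} $\{t\pm i\Theta(t)\}$ is a smooth curve in the plane of
$\zeta=p+i\theta$, also at the point $A=p^++i0$. On it
\begin{equation}\label{rh}
\sin(\beta-\Theta)=\tau m_0\sin\beta,\qquad \cot\beta=v/(u_0-u).
\end{equation}
\end{itemize}
We put $\Theta(p)=0$ for $p\ge p^+$.

\subsection{The Physical Problem and Main Results}
Let $\B$ be a compact convex set with nonempty interior, symmetric about the $x$
axis, whose leftmost point on that axis is the origin $O$. Parametrize the upper
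half of $\p\B$ by arc length $s$ from $O$, and let $\vartheta(s)$ be its
right-continuous, nonincreasing tangent angle. The \emph{nose angle} is
$\theta_W=\vartheta(0)\in(0,\pi/2]$, and $\B$ is \emph{blunt} if
$\theta_W=\pi/2$. The \emph{shoulder} is the first point $s=l$ at which
$\vartheta\le0$. Our assumption on the body is
\begin{equation}\label{L}
\vartheta\ \text{ is concave on }[0,l).
\end{equation}
Thus the curvature does not decrease before the shoulder, where a corner is
allowed. Discs, ellipses with their minor axis along the stream, circular ogives,
and flat noses with sharp or circular shoulders all satisfy \eqref{L}.

All flows are symmetric, and we describe them in $y\ge0$.

\begin{definition}\label{def}
A \emph{detached shock solution with back pressure $p_b$} consists of an even
$C^1$ function $f$ with $f(0)<0$, an unbounded closed convex symmetric set $\K$
with $\B\subset\K\subset\{x>f(y)\}$, and a state defined in
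$\Omega=\{y>0,\ x>f(y)\}\setminus\K$, with the following properties.
\begin{itemize}
\item[(a)] $\p\K$ is $C^1$ except at $O$, and contains a neighborhood of $O$ in
$\p\B$.
\item[(b)] The state belongs to $C(\overline\Omega)\cap C^1(\Omega)$ and solves
\eqref{euler}. Moreover $\sup M<1$, $u>0$ in $\Omega$, and $q>0$ on
$\overline\Omega\setminus\{O\}$.
\item[(c)] On $x=f(y)$ it is joined to $U_0$ by the Rankine--Hugoniot conditions,
with $p>p_0$. The velocity is tangent to $\p\K$ and to the axis.
\item[(d)] $p=p_b$ on $\p\K\setminus\B$, and $(p,\theta)$ has a limit at
infinity.
\end{itemize}
\end{definition}

Put $U_0$ in $\{x<f(y)\}$, and gas at rest with pressure $p_b$ in the wake
$\K\setminus\B$. The result is an entropy solution of the steady Euler system in
the whole exterior of $\B$, and the free streamlines $\p\K\setminus\B$ are
contact discontinuities. For $p_b\le p^+$ we write
\[
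\theta_\infty=\Theta(p_b),\qquad F=p_b+i\theta_\infty,\qquad
\theta^\sharp=\max_{[p_b,p^+]}\Theta ,
\]
and we let $M_b$ be the Mach number behind the shock with pressure $p_b$.

\begin{theorem}\label{thm1}
Let $\gamma>1$ and $M_0>1$, let $\B$ satisfy \eqref{L}, and let
$p_{sonic}<p_b<p^+$. Suppose that $\theta_W>\theta^\sharp$, which is automatic
if $\B$ is blunt. Then there is a detached shock solution with back pressure
$p_b$. It has these further properties.
\begin{itemize}
\item[(i)] $f$ is smooth and strictly convex, the state is smooth in $\Omega$,
and the entropy is strictly monotone across the streamlines.
\item[(ii)] In $\Omega$ we have $p_b<p<P^+$ and $M\le M_b<1$, and the map
$(p,\theta)$ is one-to-one. Along $\p\K$ the pressure decreases monotonically
from $P^+$ at $O$ to $p_b$.
\item[(iii)] $p+i\theta\to F$ at infinity, and $f'(y)\to\cot\beta(p_b)$ as
$y\to+\infty$.
\end{itemize}
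\end{theorem}

Apart from the cases of equality, the conditions on $p_b$ and $\theta_W$ cannot
be relaxed.

\begin{theorem}\label{thm2}
If a detached shock solution with back pressure $p_b$ exists, then
$p_{sonic}<p_b\le p^+$ and $\theta_W\ge\theta^\sharp$. Condition \eqref{L} is
not needed here.
\end{theorem}

Suppose $\theta_W<\theta_*$, and let $p_{strong}>p_*$ be the root of
$\Theta=\theta_W$. Then $\theta_W>\theta^\sharp$ when $p_b>p_{strong}$, and
$\theta_W<\theta^\sharp$ when $p_b<p_{strong}$. This gives statement (iii) of the
Introduction.

\begin{remark}
For $p_{sonic}<p_b<p_*$, we may regard the free streamlines as rigid walls. We
then obtain bow shocks of weak type for the complete Euler system, ahead of
infinite convex bodies with a prescribed nose.
\end{remark}

\begin{remark}
We do not prove uniqueness, and we do not treat convex bodies that violate
\eqref{L}. Our wakes have high pressure and open at the angle $\theta_\infty$.
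The case of a low pressure wake, where the flow behind the shock crosses a sonic
line, is not covered.
\end{remark}

\section{Flows Determined by Quasiconformal Maps}

In \S\S3--5 the hypotheses of Theorem \ref{thm1} are in force.

\subsection{Reduction of the Euler System}
We use Lagrangian coordinates, as in \cite{C,FLY,Yu}, but we rotate the axes
because $\theta$ may reach $\pi/2$. Put
\[
\alpha=\pi/4,\qquad z=x+iy,\qquad X+iY=e^{-i\alpha}z,\qquad \vp=\theta-\alpha .
\]
Let $\eta$ be the stream function, $d\eta=\rho u\,dy-\rho v\,dx$. Let $t(\eta)$
be the pressure with which the streamline $\eta$ leaves the shock. Then
$P=\PP(t(\eta))$, and the shock is the curve $X=\ell(\eta)$, where
\[
\ell'=\kappa(t(\eta)),\qquad
\kappa(t)=\frac{\cos(\beta(t)-\alpha)}{m_0\sin\beta(t)} .
\]
In the variable $w=\chi+i\eta$, with $\chi=X-\ell(\eta)$, the flow region becomes
the quadrant $Q=\{\chi>0,\ \eta>0\}$. With $D=\tau\sin\vp+\kappa(t)$ we have
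$\p_s=\cos\vp\,\p_\chi$ and $\tau\p_n=\p_\eta-D\p_\chi$. So \eqref{nat} becomes
\begin{equation}\label{g}
p_\eta=Dp_\chi-q\cos\vp\,\theta_\chi,\qquad
\theta_\eta=D\theta_\chi+a\cos\vp\,p_\chi ,
\end{equation}
where $t=t(\eta)$ and $q,\tau,a$ are evaluated at $(p,\PP(t))$. The Jacobian of
$g=p+i\theta$ is
\begin{equation}\label{J}
J=\cos\vp\,(ap_\chi^2+q\theta_\chi^2).
\end{equation}
For the inverse map $G=\chi+i\eta$, system \eqref{g} reads
\begin{equation}\label{G}
\chi_p=a\cos\vp\,\eta_\theta-D\eta_p,\qquad
\chi_\theta=-q\cos\vp\,\eta_p-D\eta_\theta .
\end{equation}

We only use states with $p_b\le p\le P^+$, $p_b\le t\le p^+$ and
$0\le\theta\le\pi/2$. For these $P^+\le\PP(t)\le\PP(p_b)$. Hence
\begin{equation}\label{size}
M\le M_b<1,\quad q^2\asymp\PP(t)-p,\quad \tau\asymp q^{-1},\quad
a\asymp q^{-3},\quad \kappa\asymp1,\quad\cos\vp\asymp1,
\end{equation}
with constants depending only on $U_0,\gamma,p_b$. So both systems are uniformly
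elliptic wherever $\PP(t)-p$ is bounded below.

At such a state, the matrices satisfying \eqref{G} form a two-dimensional real
space on which the determinant is positive definite. Therefore \eqref{G} is
equivalent to a Beltrami equation
\begin{equation}\label{bel}
G_{\bar\zeta}=\mu G_\zeta+\nu\overline{G_\zeta},\qquad |\mu|+|\nu|\le k<1 .
\end{equation}
Here $\mu,\nu$ are continuous functions of $(p,\theta,t)$, and $k$ depends only
on the lower bound for $\PP(t)-p$.

We need the following known results.

\smallskip
(Q1) If $\mu,\nu$ are measurable on $\mathbf C$ and $|\mu|+|\nu|\le k<1$, then
\eqref{bel} has exactly one homeomorphic $W^{1,2}_{loc}$ solution on $\mathbf C$
that fixes $0$ and $1$ \cite[Theorem 8.2.1, Corollary 6.2.4]{AIM}.

(Q2) The $K$-quasiconformal maps of $\mathbf C$ fixing two given points form a
compact family, and so do their inverses. A bounded sequence of
$K$-quasiconformal maps of a domain has a locally uniformly convergent
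subsequence. The limit is constant or $K$-quasiconformal, and the gradients
converge weakly in $L^2_{loc}$. Quasiregular maps are locally H\"older
continuous. They factor as a holomorphic function composed with a quasiconformal
map. In particular, a nonconstant $K$-quasiregular map of a half-disc cannot have
constant continuous boundary values on a segment. See \cite{AIM,LV}.

(Q3) Let $g_N$ be homeomorphisms of $\overline Q\cup\{\infty\}$ onto closed
Jordan domains, with uniformly bounded Dirichlet integrals. Suppose that
$0,i,\infty$ have fixed distinct images. Suppose also that the boundary curves,
suitably parametrized, converge uniformly to a weakly monotone parametrization of
a Jordan curve. Then the $g_N$ are equicontinuous in the spherical metric of $Q$.
This is the Courant--Lebesgue argument \cite{Co}: each point is enclosed by a
small circle or crosscut whose image is short, and the three-point condition
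decides which side of that image is small.

\subsection{Regularity and Return to the Physical Plane}

\begin{definition}
A homeomorphism $g\in W^{1,2}_{loc}(Q)$ of $Q$ into
$\{p_b<p<P^+,\ \Theta(p)<\theta<\pi/2\}$ is \emph{admissible} if:
\begin{itemize}
\item $g$ extends continuously to the imaginary half-axis, with
$g(i\eta)=t(\eta)+i\Theta(t(\eta))$, where $t:[0,\infty)\to(p_b,p^+]$ is a
decreasing homeomorphism;
\item $g$ extends continuously to the real half-axis near $0$, with $\theta=0$
there;
\item $g$ solves \eqref{g} almost everywhere.
\end{itemize}
\end{definition}

\begin{lemma}\label{phys}
An admissible map is smooth in $Q$, and $P(\eta)=\PP(t(\eta))$ extends to a
smooth even function of $\eta$. The formula
\begin{equation}\label{z}
z(w)=\int_0^\eta\frac{e^{i\beta(t(\eta'))}}{m_0\sin\beta(t(\eta'))}\,d\eta'
+\int_0^\chi\frac{e^{i\theta}}{\cos\vp}(\chi',\eta)\,d\chi'
\end{equation}
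extends to a homeomorphism of $\overline Q$ onto a closed region
$\overline\Omega$. The imaginary axis goes to a curve $x=f(y)$ whose even
extension is smooth and strictly convex. The real axis goes to a Lipschitz curve,
the \emph{wall}, which has tangent angle $\theta$ on every interval to which $g$
extends continuously. The state $(p,\theta,P)$ solves \eqref{euler} in $\Omega$,
has stream function $\eta$, and is joined to $U_0$ by a shock along $x=f(y)$.
\end{lemma}

\begin{proof}
\step1 Near a point $i\eta_0$ with $\eta_0>0$, system \eqref{g} is uniformly
elliptic. So $g$ is $W^{1,2}$ up to the boundary, because $\int J$ is finite.
Compose $g$ with a smooth local diffeomorphism that straightens the polar. This
gives $k=(k_1,k_2)$ with $k_1=0$ on $\chi=0$. By reflection and (Q2), $k$ is
H\"older continuous, and hence so is $t$.

The system now reads $k_\eta=Bk_\chi$. The matrix $B$ is a smooth function of
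$g(w)$ and $g(i\eta)$, and it has no real eigenvalue. Thus $B_{12}\ne0$, and
$\nabla k_2$ is a linear function of $\nabla k_1$. Eliminating $k_2$, we get a
uniformly elliptic equation for $k_1$ in divergence form, with H\"older
coefficients and zero boundary values. By \cite[Corollary 8.36]{GT}, $\nabla k$
is H\"older continuous up to $\chi=0$. Then so are $t'$ and $\nabla B$.
Iterating the Schauder estimates, we find that $g$ is smooth up to $\chi=0$ and
that $t$ is smooth on $(0,\infty)$. Interior smoothness follows in the same way.

\step2 By \eqref{z}, $X=\ell(\eta)+\chi$. In the variables $(X,\eta)$ we have
$Y_X=\tan\vp$, and the second equation of \eqref{g} becomes
$\p_\eta\tan\vp=\p_X(\tau/\cos\vp)$. On $\chi=0$, \eqref{z} and \eqref{rh} give
\[
Y_\eta=\frac{\sin(\beta-\alpha)-\cos(\beta-\alpha)\tan\vp}{m_0\sin\beta}
=\frac{\tau}{\cos\vp}.
\]
Hence $Y_\eta=\tau/\cos\vp>0$ everywhere. For fixed $X$ the variable $\eta$
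ranges over the interval $(0,\ell^{-1}(X))$, so $z$ is one-to-one. Since
$|Y_X|\le1$, the monotone limit of $Y$ as $\eta\downarrow0$ is locally uniform
and Lipschitz. This gives the extension to $\overline Q$ and the wall.

The formulas for $Y_X$ and $Y_\eta$ say that $\eta$ is the stream function.
Therefore \eqref{g} is \eqref{nat}. On $\chi=0$ the state is the polar state with
pressure $t(\eta)$, and the curve has inclination $\beta(t(\eta))$. So the
Rankine--Hugoniot and entropy conditions hold, and $f'=\cot\beta(t(\eta))$ is
strictly increasing.

\step3 Near $w=0$ the derivative of $z$ is continuous and invertible up to the
boundary, and $\theta$ is small. So there we may pass, by a bi-Lipschitz change
of variables, to the coordinates of \S3.1 with $\alpha=0$. Extend $p$ evenly and
$\theta$ oddly across $\eta=0$. By \eqref{rh}, $\kappa=\cot\beta/m_0$ is now a
smooth odd function on the polar near $A$, while $\PP$ is smooth and even. The
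extended map therefore solves \eqref{g} in a half-disc and sends its diameter
into the polar. Step 1 applies at the origin and gives the smoothness of
$P(\eta)$ and of $f$ there.
\end{proof}

\section{Flows Past Approximating Bodies}

Let $\sigma$ be the image of arc length on $[0,l)$ under $\vartheta$. By
\eqref{L}, $\sigma$ consists of a \emph{nondecreasing} density on
$(0,\theta_W)$, the radius of curvature, and possibly an atom at $\theta_W$. It
gives positive mass to every interval $[\theta,\theta_W]$ with
$\theta<\theta_W$. For a large integer $N$, let $\sigma_N$ be obtained by adding
$1/N$ to both the density and the atom.

\subsection{Staircase Domains and a Fixed Point}
Put
\[
\bar p=P^+-\frac1N,\qquad \ve_N=\frac{\theta_W-\theta_\infty}{2N},\qquad
\theta_j=\theta_\infty+2j\ve_N\quad(1\le j\le N).
\]
For $\delta\in[0,\infty)^N$ let $\varpi_0=p_b$ and
$\varpi_j=p_b+\delta_1+\dots+\delta_j$, and put $\Xi(p)=\theta_j$ for
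$\varpi_{j-1}<p\le\varpi_j$. Let $\Delta$ be the set of those $\delta$ for which
\[
\varpi_N=\bar p,\qquad \delta_N\ge1/N,\qquad
\Xi\ge\Theta+\ve_N\ \text{ on }(p_b,\bar p).
\]
The last condition is equivalent to the inequalities
\begin{equation}\label{con}
\varpi_j\le c_j:=\inf\{p>p_b:\ \Theta(p)>\theta_j-\ve_N\},\qquad 1\le j\le N,
\end{equation}
with $\inf\emptyset=\infty$. So $\Delta$ is compact and convex. For large $N$ it
contains $(0,\dots,0,\bar p-p_b)$, because $\theta_W>\theta^\sharp$.

For $\delta\in\Delta$ consider the Jordan domain
\[
H=\{p+i\theta:\ p_b<p<\bar p,\ \Theta(p)<\theta<\Xi(p)\}.
\]
Starting at $A$ and going counterclockwise, its boundary consists of four arcs:
\begin{itemize}
\item the \emph{axis}, on which $\theta=0$;
\item the \emph{lid}, on which $p=\bar p$;
\item the \emph{staircase} from $\bar p+i\theta_W$ to $F$, along which $p$ and
$\theta$ are nonincreasing;
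\item the arc $\Pi$ of the polar from $F$ back to $A$.
\end{itemize}
The staircase is made of \emph{faces} $\theta=\theta_j$, of length $\delta_j$,
and of \emph{steps}, the maximal segments on which $p$ is constant. In the
physical plane, faces will be straight pieces of the wall and steps will be
isobaric arcs. The lid cuts off the stagnation point.

Fix an interior point $E$ of $\Pi$. Let $g:\overline Q\cup\{\infty\}\to\overline H$
be a homeomorphism with
\begin{equation}\label{norm}
g(0)=A,\qquad g(i)=E,\qquad g(\infty)=F .
\end{equation}
Put $I_j=[\theta_j,\theta_{j+1})$ for $j<N$, and $I_N=\{\theta_W\}$. Define
\[
L_j=\int\frac{d\chi}{\cos\vp(\chi,0)},\qquad r_j=\frac{L_j}{\sigma_N(I_j)},
\]
where the integral is over the interval that $g$ maps to the points of the
staircase with $\theta\in I_j$. By \eqref{z}, $L_j$ is the length of the
corresponding part of the wall. The wall matches the body, up to scale, where the
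ratios $r_j$ are equal.

\begin{lemma}\label{fix}
There are $\delta\in\Delta$ and an admissible homeomorphism
$g:\overline Q\cup\{\infty\}\to\overline H$ that satisfies \eqref{norm} and
\begin{equation}\label{VI}
\sum_{j=1}^N r_j(\delta_j'-\delta_j)\ge0\qquad\text{for all }\delta'\in\Delta .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal X$ be the closed convex set of measurable functions
$b:Q\to[p_b,p^+]$ in $L^1(Q,e^{-|w|}d\chi\,d\eta)$. Take
$(b,\delta)\in\mathcal X\times\Delta$, and let $\Phi:Q\to H$ be the conformal map
normalized by \eqref{norm}.

\step1 Consider \eqref{G} on $H$, with $t$ replaced by $b(\Phi^{-1}(\zeta))$.
This is a linear system. It is uniformly elliptic, since $\PP(b)-p\ge1/N$. For
$h=G\circ\Phi$ it is an equation of the form \eqref{bel} on $Q$, with
coefficients $\tilde\mu=(\mu\circ\Phi)\overline{\Phi'}/\Phi'$ and
$\tilde\nu=\nu\circ\Phi$. Extend $\tilde\mu$ to $\mathbf C$ by
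$\tilde\mu(\bar w)=\overline{\tilde\mu(w)}$ and $\tilde\mu(-w)=\tilde\mu(w)$, and
extend $\tilde\nu$ in the same way. Let $h$ be the solution given by (Q1).

Uniqueness gives $h(\bar w)=\overline{h(w)}$, so $h$ is increasing on the real
axis. The equation is linear over $\mathbf R$, so uniqueness also gives
$-h(-w)=c\,h(w)$ with $c>0$. Applying this twice, we get $c=1$. Hence $h$
preserves both axes and maps $Q$ onto $Q$. Multiply $h$ by a positive constant so
that $h(i)=i$, and put $g=\Phi\circ h^{-1}$. This map satisfies \eqref{norm}.

\step2 With $r=(r_1,\dots,r_N)$ computed from $g$, define
\[
T(b,\delta)=\bigl(\tilde b,\ \operatorname{proj}_\Delta(\delta-r)\bigr),\qquad
\tilde b(w)=\re g\bigl(i\,\im h(w)\bigr).
\]
The curve $\p H$ depends continuously on $\delta$. By Rad\'o's theorem
\cite[Theorem 2.11]{P}, $\Phi$ depends continuously on $\delta$, uniformly on
$\overline Q\cup\{\infty\}$. By (Q2), every sequence in $\mathcal X\times\Delta$
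has a subsequence along which $\delta$ converges and $h,h^{-1}$ converge locally
uniformly. Along it $\tilde b$ converges pointwise and the $L_j$ converge. So $T$
has relatively compact range.

If $(b,\delta)$ itself converges, then along a subsequence
$\tilde\mu,\tilde\nu$ converge boundedly almost everywhere, and $\nabla h$
converges weakly. The limit of $h$ solves the limiting equation, and (Q1)
identifies it. So $T$ is continuous.

Schauder's theorem gives a fixed point. There $b=t(\eta)$ with
$t(\eta)=\re g(i\eta)$, so $g$ solves \eqref{g} and is admissible. Finally,
$\delta=\operatorname{proj}_\Delta(\delta-r)$ is equivalent to \eqref{VI}.
\end{proof}

\subsection{Curvature of the Isobaric Arcs}
Let $g$ be the map of Lemma \ref{fix}, and $G=\chi+i\eta$ its inverse.

\begin{lemma}\label{key}
Along each step, the radius of curvature $ds/|d\theta|$ of the wall is a
nonincreasing function of $\theta$.
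\end{lemma}

\begin{proof}
By Lemma \ref{phys} we may regard $a,q,\tau$ as smooth functions of $(p,\eta)$.
Schauder estimates for \eqref{G} show that $G$ is smooth in $H$. Eliminating
$\chi$ from \eqref{G}, and using $\p_p\tau=a$, we obtain
\begin{equation}\label{eta}
(a\eta_\theta)_\theta+(q\eta_p)_p=\tau\eta_p\qquad\text{in }H .
\end{equation}
This equation is invariant under translations in $\theta$.

Near an interior point of a step, $G$ is H\"older continuous by reflection, and
$\eta=0$ on the step. So $G$ is $C^1$ up to the step. There \eqref{G} gives
$ds/|d\theta|=q\eta_p$, and $q=q(p,P^+)$ is constant. It is therefore enough to
prove, for $\theta'<\theta''$ inside a step at the level $p=c$, that
\begin{equation}\label{goal}
\eta(p,\theta'')\le\eta(p,\theta')\qquad\text{for $p>c$ close to $c$}.
\end{equation}
We cannot compare $\eta$ with its translate in all of $H$, because the opposite
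inequality holds near the axis. We separate the two regions by an angle function.

\step1 Consider the pairs $(\zeta,\zeta')$ of points of
$\overline H\setminus\{F\}$ with $\re\zeta=\re\zeta'$ and $\im\zeta<\im\zeta'$.
The sections $p=\mathrm{const}$ of $\overline H$ are intervals starting at
$\Theta(p)$, so these pairs form a contractible set. Since $G$ is one-to-one,
there is a continuous branch
\[
\A(\zeta,\zeta')=\arg\bigl(G(\zeta')-G(\zeta)\bigr).
\]
If one point of a pair lies on $\p H$, then the pair belongs to one of the
following three connected sets.

(a) \emph{$\zeta'$ lies on the lid or the staircase.} Here the difference
$G(\zeta')-G(\zeta)$ has imaginary part $\le0$. We choose the branch so that
$\A\in[\pi,2\pi]$ on this set. As $\theta$ increases, $\chi$ decreases along a
step and increases along the lid. So $\A=\pi$ for pairs on a step, and $\A=2\pi$
for pairs on the lid.

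(b) \emph{$\zeta$ lies on the axis.} Here the imaginary part is $\ge0$. This set
contains pairs on the lid, so $\A\in[2\pi,3\pi]$ on it.

(c) \emph{$\zeta$ lies on $\Pi$.} Here the real part is $\ge0$. For $\zeta=A$ we
have $G(\zeta)=0$, and (b) gives $\A\in[2\pi,5\pi/2]$. So
$\A\in[3\pi/2,5\pi/2]$ on this set.

In all three cases $\A\ge\pi$.

\step2 Fix $\omega>0$. Put $\eta_1(\zeta)=\eta(\zeta+i\omega)$ and
$V=\eta_1-\eta$, and let
\[
\mathcal U=\{\zeta\in H:\ \zeta+i\omega\in H,\ \ 0<\A(\zeta,\zeta+i\omega)<\pi\}.
\]
Then $V>0$ in the open set $\mathcal U$. At a point of $\p\mathcal U$ other than
$F$, Step 1 shows that $\A$ equals $0$ or $\pi$, so $V=0$. If
$F\in\p\mathcal U$, then $F+i\omega$ lies on the last step, and
$0<V\le\eta_1\to0$ as $\zeta\to F$ in $\mathcal U$. Thus $V\to0$ on all of
$\p\mathcal U$.

The set $\overline{\mathcal U}+i\omega$ is a compact subset of
$\overline H\setminus\{F\}$, and $G$ is quasiconformal. Hence $\eta_1$ and $\eta$
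are bounded in $\mathcal U$, and $\nabla\eta_1\in L^2(\mathcal U)$.

\step3 We show that $\mathcal U$ is empty, by a truncation familiar from
uniqueness proofs for quasilinear equations \cite{CM}. Let $\hat a$ and
$\hat\tau$ be the primitives of $a$ and $\tau$ in $\eta$ that vanish at $\eta=0$.
Then $a\eta_\theta=\p_\theta(\hat a(p,\eta))$ and
$\tau\eta_p=\p_p(\hat\tau(p,\eta))-\hat a$. Write $[\,\cdot\,]$ for the value on
$\eta_1$ minus the value on $\eta$. Put
\[
Z(\theta)=\cos\tfrac32(\theta-\tfrac\pi4),\qquad
S(V)=\min\{1,(V/\ve-1)_+\}.
\]
Then $Z\ge\cos(3\pi/8)>0$ on $[0,\pi/2]$, and $Z''+Z=-\frac54Z$. The function
$ZS(V)$ has compact support in $\mathcal U$. Test the difference of the equations
\eqref{eta} for $\eta_1$ and $\eta$ with it, and integrate by parts. This gives
\[
\frac54\int_{\mathcal U}SZ[\hat a]
=-\int_{\mathcal U}S'\Bigl\{Z\bigl([a\eta_\theta]V_\theta+[q\eta_p]V_p\bigr)
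-Z'[\hat a]V_\theta-Z[\hat\tau]V_p\Bigr\}.
\]
We have $[a\eta_\theta]=a(p,\eta)V_\theta+[a]\p_\theta\eta_1$, and similarly for
$[q\eta_p]$. Also $[a],[q],[\hat a],[\hat\tau]$ are all $O(V)$. So the expression
in braces is at least
\[
c|\nabla V|^2-CV(1+|\nabla\eta_1|)|\nabla V|\ \ge\ -C'V^2(1+|\nabla\eta_1|^2).
\]
Now $S'=1/\ve$ where $\ve<V<2\ve$, and $S'=0$ elsewhere. The right-hand side is
therefore at most $C''\ve$. Letting $\ve\to0$, we get
$\int_{\mathcal U}Z[\hat a]\le0$. Since $[\hat a]>0$ in $\mathcal U$, this set is
empty.

\step4 Take $\omega=\theta''-\theta'$. For $p>c$ close to $c$, the angle
$\A(p+i\theta',p+i\theta'')$ is close to $\pi$. By Step 3 it does not lie in
$(0,\pi)$. Hence $V\le0$ there, which is \eqref{goal}.
\end{proof}

\subsection{Matching the Body}
Let $j_0$ be the least index with $\delta_{j_0}>0$. The wall reaches the pressure
$p_b$ at the point $p_b+i\theta_{j_0}$ of the staircase.

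\begin{lemma}\label{match}
There is $\ve_0>0$, independent of $N$, such that for all large $N$
\begin{equation}\label{gap}
\Xi-\Theta\ge\ve_0\qquad\text{on }(p_b,\bar p).
\end{equation}
Moreover, with $\lambda_N=\min_jr_j$, we have $r_j=\lambda_N$ for $j_0\le j<N$,
and either $r_N=\lambda_N$ or $\delta_N=1/N$.
\end{lemma}

\begin{proof}
\step1 Let $j<N$ and $\delta_j>0$. Moving a small amount from $\delta_j$ to
$\delta_k$, with $k>j$, preserves \eqref{con}. So \eqref{VI} gives $r_j\le r_k$.

Suppose that $\delta_{j+1}=0$. Then $j+1<N$, and the parts of the staircase with
$\theta_j<\theta<\theta_{j+1}$ and with $\theta\in I_{j+1}$ lie on the same step.
Since $L_j$ also counts a face of positive length, Lemma \ref{key} gives
$L_{j+1}<L_j$. On the other hand $\sigma_N(I_{j+1})\ge\sigma_N(I_j)$, because the
density of $\sigma$ is nondecreasing. So $r_{j+1}<r_j$, a contradiction. We
conclude that
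\begin{equation}\label{order}
\delta_j>0\ \text{ for all }j\ge j_0,\qquad r_{j_0}\le r_{j_0+1}\le\dots\le r_N .
\end{equation}

\step2 Put $\theta^\dagger=(\theta^\sharp+\theta_W)/2$, and let $j_1$ be the
least index with $\theta_{j_1}\ge\theta^\dagger$. For large $N$,
$\sigma_N([\theta_{j_1},\theta_W])$ is bounded below. Fix $R_0>0$ so small that
$2R_0<\theta^\dagger-\theta^\sharp$, and that $\Theta(p)>\theta_\infty-R_0$
implies $p+R_0<p^+$.

Let $\zeta_0=p'+i\Xi(p')$, and suppose that $e:=\Xi(p')-\Theta(p')<R_0$. Then
$p'+R_0<p^+$ and $\Xi(p')+R_0<\theta^\dagger$. In particular $j_0<j_1$. By
\eqref{order},
\[
\sum_{j_0\le j<j_1}L_j\le r_{j_1}\sigma_N((0,\theta_W])\le C\sum_{j\ge j_1}L_j .
\]
Let $\chi_*=G(\varpi_{j_1-1}+i\theta_{j_1})$. Arc length on the wall is
comparable to $\chi$. So $G/\chi_*$ maps the part of the staircase with
$\theta_{j_0}\le\theta<\theta_{j_1}$ into an interval $[1,C_1]$, with $C_1$
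independent of $N$.

For $e<R<R_0$, the circle $|\zeta-\zeta_0|=R$ meets this part of the staircase at
a point with $p\ge p'$ and $\theta\ge\Xi(p')$. Follow the circle clockwise from
that point to $\zeta_0-iR$. This arc stays below the graph of $\Xi$, lies in
$p'\le p<p^+$, and ends below the polar. So it contains a crosscut of $H$ ending
on $\Pi$. The image of the crosscut under $G/\chi_*$ joins $[1,C_1]$ to the
imaginary axis, and hence has spherical length at least some $c_1>0$.

In $H\cap\{p<p^+\}$ the map $G$ is $K$-quasiconformal with $K$ independent of
$N$, by \eqref{size}. So the spherical Dirichlet integral of $G/\chi_*$ over this
set is at most a constant $C_2$. Applying the Cauchy--Schwarz inequality on each
circle and integrating in $R$, we get $c_1^2\log(R_0/e)\le2\pi C_2$. This proves
\eqref{gap}.

\step3 When $\ve_N<\ve_0$, all the inequalities \eqref{con} are strict. For
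$j\ge j_0$ this follows from \eqref{gap}. For $j<j_0$ it holds because
$\varpi_j=p_b$ and $\theta_j-\ve_N>\theta_\infty$. So a small amount can be moved
to any $\delta_k$ from any $\delta_j$ that exceeds its lower bound. By
\eqref{VI}, $r_j=\lambda_N$ for every such $j$. In view of \eqref{order}, this is
the last assertion.
\end{proof}

\section{Existence of Detached Shocks: Proof of Theorem \ref{thm1}}

Let $g_N=p_N+i\theta_N:Q\to H_N$ be the maps of Lemma \ref{fix}, with shock
pressures $t_N$. In this section $\theta_N$ always denotes the function
$\im g_N$. We pass to subsequences without comment.

\step1 \emph{Compactness.} Ellipticity degenerates as $p\to P^+$, so we collapse
the line $p=P^+$ by the map $\Lambda(p,\theta)=(p,(P^+-p)\theta)$. By \eqref{g},
\eqref{J} and \eqref{size},
\[
|\nabla p_N|^2\le CqJ,\qquad |\nabla\theta_N|^2\le Cq^{-3}J,\qquad
P^+-p_N\le Cq^2 .
\]
Hence $\int_Q|\nabla(\Lambda\circ g_N)|^2\le C\int_QJ=C|H_N|$ is bounded.

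The staircases are monotone curves, so they converge uniformly when parametrized
by $p+\theta$. By \eqref{gap}, the curves $\Lambda(\p H_N)$ then converge to a
Jordan curve in the sense of (Q3). So $\Lambda\circ g_N$ converges uniformly on
$\overline Q\cup\{\infty\}$.

Thus $p_N\to p$ uniformly. On the relatively open set where $p<P^+$, the maps
$g_N$ converge locally uniformly to a continuous map $g=p+i\theta$, which
satisfies \eqref{norm}. The functions $t_N$ converge uniformly to a nonincreasing
function $t$.

\step2 \emph{The limit is admissible.} The $g_N$ are uniformly quasiconformal
near each point where $p<P^+$, in particular near the imaginary axis. Suppose $t$
were constant on an interval. By (Q2), $g$ would be constant on a component of
$Q\cap\{p<P^+\}$. By continuity that component would be closed in $Q$, and so
equal to $Q$. This contradicts \eqref{norm}. Hence $t$ is strictly decreasing.

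For $\eta\ge\eta_0>0$ and large $N$, we now have
$\PP(t_N(\eta))-p_N\ge\PP(t_N(\eta_0))-P^+\ge c(\eta_0)>0$. By (Q2), $g_N$
converges locally uniformly in all of $Q$ to a homeomorphism $g$. It solves
\eqref{g}, since the coefficients converge locally uniformly and the gradients
converge weakly. Being open, $g$ satisfies $p_b<p<P^+$ and
$\Theta(p)<\theta<\pi/2$ in $Q$. Near $0$ on the real axis we have
$\theta_N=0$, and so $\theta=0$. Thus $g$ is admissible, and Lemma \ref{phys}
gives a flow in a domain $\Omega$.

Let $\chi_N^0$ and $\chi_N^s$ be the real points that $g_N$ maps to
$\bar p+i\theta_W$ and to $p_b+i\theta_{j_0}$. By equicontinuity at $\infty$, for
each $\ve>0$ the sets
\begin{equation}\label{tight}
\{\chi:\ \theta_N(\chi,0)\ge\theta_\infty+\ve\}
\quad\text{are bounded uniformly in }N .
\end{equation}
By \eqref{gap} we may therefore assume that $\chi_N^0\to\chi^0$,
$\chi_N^s\to\chi^s<\infty$ and $\theta_{j_0}\to\theta^s>\theta_\infty$.

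The monotonicity of $g_N$ on the real axis passes to the limit. The set
$\mathcal I=\{\chi:p(\chi,0)=P^+\}$ is a compact subinterval of $(0,\chi^s)$
containing $\chi^0$. To the left of $\mathcal I$ we have $\theta=0$. To the right
of it, $p$ and $\theta$ are nonincreasing, and $p=p_b$ on $[\chi^s,\infty)$.

\step3 \emph{The flow stagnates at one point only.} Regard $\eta$ as a function
of $z$, so that $\nabla\eta=\rho q\,ie^{i\theta}$. Let $\eta_{ss}$ and
$\eta_{nn}$ be the diagonal entries of its Hessian in the frame
$(e^{i\theta},ie^{i\theta})$. By \eqref{nat},
\[
\eta_{ss}=\frac{\p_np}{q},\qquad
\eta_{nn}=-(1-M^2)\frac{\p_np}{q}+\tfrac12\p_P(\rho^2q^2)\,P'(\eta).
\]
The function $\rho^2q^2$ is smooth in $(p,P)$ up to $p=P$. By Lemma \ref{phys},
$|P'(\eta)|\le C\eta$ for small $\eta$. So near the wall the positive function
$\eta$ satisfies the uniformly elliptic inequality
\[
(1-M^2)\eta_{ss}+\eta_{nn}\le C\eta .
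\]
Suppose $\mathcal I$ has positive length. On the corresponding arc of the wall,
$\eta$ and $|\nabla\eta|=\rho q$ both tend to zero. Take a point of $\Omega$ very
close to an interior point of this arc. The largest disc in $\Omega$ centered
there touches the arc, and this contradicts Hopf's lemma \cite[Lemma 3.4]{GT}.

Hence $\mathcal I=\{\chi^0\}$. We translate the flow so that $z(\chi^0)=O$. The
wall then begins with a segment of the negative $x$ axis of positive length, so
$f(0)<0$. The velocity tends to zero at $O$, and the state is continuous on
$\overline\Omega$.

\step4 \emph{The wall follows the body.} Let $\mathfrak m_N$ be the image under
$\theta_N(\cdot,0)$ of the arc length $d\chi/\cos(\theta_N-\alpha)$ on
$(\chi_N^0,\infty)$. Let $\mathfrak m_N'$ be the image of the same measure on
$(\chi_N^0,\chi_N^s)$. Define $\mathfrak m$ and $\mathfrak m'$ from the limit
flow in the same way.

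By Step 3, $\theta_N(\cdot,0)$ converges boundedly except at one point. With
\eqref{tight}, this shows that $\mathfrak m_N\to\mathfrak m$ and
$\mathfrak m_N'\to\mathfrak m'$ against continuous functions with compact support
in $(\theta_\infty,\theta_W]$.

By Lemma \ref{match}, $\mathfrak m_N(I_j)=L_j\ge\lambda_N\sigma_N(I_j)$ for all
$j$, with equality for $j_0\le j<N$. For $j=N$ equality holds up to $o(1)$.
Indeed, if it fails then $\delta_N=1/N$. In that case $p_N\ge P^+-2/N$ on the
face $\theta=\theta_W$, and $L_N\to0$ by Step 3.

Summing over $j\ge j_1$ and using \eqref{tight}, we see that $\lambda_N$ is
bounded above. Summing over $j\ge j_0$ and using $\chi^0<\chi^s$, we see that it
is bounded away from zero. So $\lambda_N\to\lambda\in(0,\infty)$. The problem is
invariant under dilations, so we may divide all lengths by $\lambda$. Since the
intervals $I_j$ shrink to points, we obtain
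\begin{equation}\label{final}
\mathfrak m'=\sigma|_{[\theta^s,\theta_W]},\qquad
\mathfrak m\ge\sigma\ \text{ on }(\theta_\infty,\theta_W].
\end{equation}

The tangent angle is nonincreasing along the wall beyond $O$, and also along
$\p\B$. A nonincreasing function of arc length is determined by its distribution.
So the first relation in \eqref{final} says that the wall from $O$ to $z(\chi^s)$
is an initial arc of $\p\B$, of positive length.

\step5 \emph{The free streamline stays outside the body.} Let $\K$ be the convex
set bounded by the wall beyond $O$ and its mirror image. In $y\ge0$ it is the
intersection of the half-planes
\[
\im(ze^{-i\theta})\le\int_{(\theta,\theta_W]}\sin(\theta'-\theta)\,
d\mathfrak m(\theta'),\qquad\theta_\infty<\theta\le\theta_W .
\]
The maximum of $\im(ze^{-i\theta})$ over $\B$ is the same integral with $\sigma$
in place of $\mathfrak m$. By the second relation in \eqref{final},
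$\B\subset\K$. By Step 4, every point of $\p\K\setminus\B$ in $y\ge0$ has
$\chi>\chi^s$, so $p=p_b$ there.

All the conditions of Definition \ref{def} now hold. Properties (i)--(iii) follow
from Lemma \ref{phys}, \eqref{size}, Step 2 and the continuity of $g$ at
$\infty$. Theorem \ref{thm1} is proved.\qed

\section{Necessary Conditions for Detachment: Proof of Theorem \ref{thm2}}

Consider any detached shock solution, and regard $\zeta=p+i\theta$ as a map on
$\overline\Omega\setminus\{O\}$. It sends the shock into the subsonic part of the
polar, and it sends the foot of the shock to $A$. Its limit at infinity lies on
the polar and has real part $p_b$. Since $\sup M<1$, this gives
$p_{sonic}<p_b\le p^+$.

Suppose that $\theta_W<\theta^\sharp$. Since $\K$ is convex and unbounded, we have
$0\le\theta\le\theta_W$ on $\p\K$ and on the axis. In particular the limit at
infinity is $F$. Choose $p'\in(p_b,p^+)$ with $p'\ne p(O)$ and
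$\Theta(p')>\theta_W$, and then choose $\theta'\in(\theta_W,\Theta(p'))$.

Remove from $\Omega$ small neighborhoods of $O$ and $\infty$ by two crosscuts, on
which $p\ne p'$. We compute the winding number of the image of the resulting
boundary about $p'+i\theta'$, by counting crossings of the ray
$\{p=p',\ \theta>\theta'\}$. Only the shock contributes. With the positive
orientation of the boundary, its image runs within the polar from a point near
$F$ to $A$. So it makes one net crossing in the direction of increasing $p$, and
the winding number is $-1$.

But by \eqref{nat} the Jacobian of $\zeta$ with respect to $(x,y)$ is
\[
\frac{a(\p_sp)^2+q(\p_s\theta)^2}{\tau}\ge0 ,
\]
so the degree cannot be negative. This contradiction proves Theorem
\ref{thm2}.\qed

\end{document}
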